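\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{Absence of Necks for the Harmonic Map Flow\\ into Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the harmonic map flow from a closed surface into a compact homogeneous manifold, for instance a round sphere, has a continuous limit at a finite singular time, and that it forms no neck along any sequence of times. This establishes Topping's continuity conjecture for these targets. The proof rests on a bound, summed over all scales, for the residues of the Noether currents. For symmetric targets we show moreover that every finite time singularity is strictly of type II and that the limit is H\"older continuous.
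\end{abstract}

\section*{Introduction}

When a family of maps loses compactness by bubbling, two things can go wrong in the annuli which separate the scales. These annuli, the \emph{necks}, may retain some energy. They may also be mapped onto long curves, so that the bubbles do not touch the weak limit. The second defect is harder to exclude, since a curve can be drawn at an arbitrarily small cost in energy.

The harmonic map flow was introduced by Eells and Sampson \cite{ES}. Let $\Sigma$ be a closed Riemannian surface and $N\subset\R^m$ a closed Riemannian manifold. The flow is the equation
\begin{equation}\label{flow}
\p_tu=\tau(u),\qquad u:\Sigma\times[0,T)\to N,
\end{equation}
where the tension field $\tau(u)$ is the negative gradient of $E(u)=\frac12\int_\Sigma|du|^2$. Struwe \cite{St} proved that, if $T<\infty$, then $u(t)$ converges as $t\to T$ to a map $u(T)$, weakly in $W^{1,2}$ and smoothly away from finitely many points. The map $u(T)$ is called the \emph{body map}. Singular points do occur, already for $N=S^2$ \cite{CDY,RS,DPW}. Along suitable sequences of times the lost energy is that of finitely many harmonic spheres \cite{Q1,DT}, and these spheres are not separated from each other by necks \cite{QT,LW}.

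In the present work we study the last neck, which joins the bubbles to the body map. \emph{Is $u(T)$ continuous?} The question was left open in \cite{QT,LW} and is raised explicitly in \cite{Q2}. Topping \cite{T1} constructed a smooth target for which the answer is no, and conjectured that it is yes for real analytic targets. As far as we know, this had remained open even for $N=S^2$. The best results we know of need an assumption on the solution. Song and Waldron \cite{SW} treat almost holomorphic maps into K\"ahler manifolds of nonnegative bisectional curvature. Waldron \cite{W1} proves that $u(T)$ is H\"older continuous if the singularity is \emph{strictly of type II}, which means that the bubbles have scale $O((T-t)^{(1+\alpha)/2})$ for some $\alpha>0$.

Our approach comes from the work of Laurain and Rivi\`ere \cite{LR} on Willmore surfaces, where the behaviour of a degenerating annulus is read off from the residues of the conservation laws given by Noether's theorem. For a Killing field $X$ of $N$, the corresponding current and its flux through a circle are
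\[
J_X=\langle du,X(u)\rangle,\qquad \int_{\p B(x,\rho)}\langle\p_\nu u,X(u)\rangle .
\]
The flux vanishes for a harmonic map of the disc. Along the flow it does not, and it measures the speed at which the neck is drawn. It is convenient to average it over the radii $\rho\approx\sqrt s$ by means of the heat kernel $p_s$ of $\Sigma$. We call \emph{residue} the quantity
\begin{equation}\label{res}
c_X(x,s,t)=\int_\Sigma\langle J_X(t),\,dp_s(x,\cdot)\rangle .
\end{equation}
These residues control the neck when the isometry group of $N$ is transitive, that is, when $N$ is \emph{homogeneous}. Here is our main result.

\begin{thm}\label{th1}
Let $N$ be a compact homogeneous Riemannian manifold, and let $u$ be a smooth solution of \eqref{flow} with $0<T\le\infty$.
\begin{enumerate}
\item[(i)] If $T<\infty$, the body map $u(T)$ is continuous on $\Sigma$.
\item[(ii)] Let $t_k\to T$, $x_k\in\Sigma$ and $0<r_k<R_k\to0$ be any sequences such that
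\begin{equation}\label{neck}
\lim_{k\to\infty}\ \sup_{r_k\le\rho\le R_k}E\big(u(t_k);B(x_k,2\rho)\setminus B(x_k,\rho)\big)=0 .
\end{equation}
Set $\Omega_k(\Lambda)=B(x_k,R_k/\Lambda)\setminus B(x_k,\Lambda r_k)$. Then
\[
\lim_{\Lambda\to\infty}\limsup_{k\to\infty}\Big(E\big(u(t_k);\Omega_k(\Lambda)\big)+\osc_{\Omega_k(\Lambda)}u(t_k)\Big)=0 .
\]
\end{enumerate}
\end{thm}

\begin{rem}
Condition \eqref{neck} is the one satisfied by the neck regions of a bubble tree, and no assumption is made on the tension of $u(t_k)$. Decompositions of the energy valid at all times were obtained for $S^2$ by Jendrej, Lawrie and Schlag \cite{JLS}. The main point of (ii) is the control of the oscillation. By Topping's example, some hypothesis on $N$ is necessary. Homogeneous metrics are analytic, but we do not prove his conjecture for all analytic targets.
\end{rem}

For symmetric targets, such as spheres, projective spaces, Grassmannians and compact Lie groups with bi-invariant metrics, the same currents give a rate. In particular the hypothesis of \cite{W1} always holds.

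\begin{thm}\label{th2}
Let $N$ be a compact Riemannian symmetric space and $u$ a smooth solution of \eqref{flow} with $T<\infty$. There is $\alpha\in(0,1)$, depending only on $N$ and $E(u(0))$, with the following property. For every $x_0\in\Sigma$ there are $C,r_0>0$ such that, with $d=\dist(x_0,y)$,
\begin{equation}\label{rate}
|du(y,t)|\le C\left(\frac1{d^{1-\alpha}}+\frac{(T-t)^{\frac{1+\alpha}2}}{d^{2}}\right)
\end{equation}
whenever $T-r_0^2\le t\le T$ and $C(T-t)^{\frac{1+\alpha}2}<d<r_0$. Hence every singularity is strictly of type II, and $u(T)\in C^{0,\alpha}(\Sigma,N)$.
\end{thm}

Coming back to theorem \ref{th1}, the difficulty lies at the scales larger than $\sqrt{T-t}$. There the tension is too large for $u(t)$ to be treated as an almost harmonic map, and the residues depend on the scale, unlike those of \cite{LR}. Finiteness of the energy makes the fluxes through dyadic circles square summable, whereas continuity calls for summability. We gain it by showing that $J_X$ solves a linear parabolic equation with a source of size $|\p_tu||du|$. Since $dp_s(x,\cdot)$ is small near $x$, a bubble located at $x$ contributes very little to the residue. Theorem \ref{th2} rests on a quantitative form of Valli's theorem \cite{V} that harmonic spheres in $SU(n)$ have energy in $8\pi\Z$. We prove it in the appendix, using the family of connections of Uhlenbeck \cite{U}. For $S^2$, inequalities of this kind are due to Topping \cite{T2} and Waldron \cite{W2}, by other methods.

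The conservation laws we use are classical, see Chen \cite{Ch} for the flow into spheres and H\'elein \cite{H1} for homogeneous targets. Their combination with the $L^{2,1}$--$L^{2,\infty}$ duality is due to Lin and Rivi\`ere \cite{LiR}. They have been used to exclude necks for elliptic approximations of harmonic maps by Li and Zhu \cite{LZ}, Bayer and Roberts \cite{BR}, and Li and Qi \cite{LQ}.

\section{Preliminaries}

\subsection{Notations}
We write $e=\frac12|du|^2$, $E(u;U)=\int_Ue$ and $E_0=E(u(0))$. The dissipation is
\[
D(t_0,t_1)=\int_{t_0}^{t_1}\!\!\int_\Sigma|\p_tu|^2=E(u(t_0))-E(u(t_1))\le E_0 .
\]
Unless otherwise stated, $C$ depends only on $\Sigma$, $N$ and $E_0$. Passing to a double cover, we assume that $\Sigma$ is oriented. Once a centre $x\in\Sigma$ is chosen, $d$ denotes the distance to $x$.

If $N$ is homogeneous, a basis $X_1,\dots,X_q$ of its Killing fields spans every tangent space. The operator $S=\sum_iX_i\otimes X_i$ is then invertible. As in \cite{H1}, the fields $Y_i=S^{-1}X_i$ give
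\begin{equation}\label{frame}
du=\sum_{i=1}^qY_i(u)\,J_{X_i}.
\end{equation}
We extend the $Y_i$ to bounded Lipschitz maps on $\R^m$.

\subsection{The heat kernel}
For $0<s\le2$ the function $p_s=p_s(x,\cdot)$ satisfies
\begin{equation}\label{heat}
0\le p_s\le\frac Cs\,e^{-d^2/Cs},\qquad |dp_s|\le C\Big(\frac d{s^2}+\frac1s\Big)e^{-d^2/Cs}.
\end{equation}
The second bound is the usual Gaussian gradient estimate when $d\ge\sqrt s$. For $d\le\sqrt s$ it follows by differentiating the short time expansion of $p_s$, see \cite[Chapter 2]{BGV}. Together with the spectral gap it gives, for all $s>0$,
\begin{equation}\label{smooth}
\|dp_s\|_{L^2}\le\frac Cs,\qquad \|d\,e^{s\Delta}f\|_{L^\infty}\le\frac Cs\|f\|_{L^2}.
\end{equation}

\begin{lemma}\label{lmax}
Every smooth function $\zeta$ on $\Sigma$ satisfies
\[
\int_0^\infty\|d\,e^{\sigma\Delta}\zeta\|_{L^\infty}^2\,d\sigma\le C\|d\zeta\|_{L^2}^2 .
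\]
\end{lemma}

\noindent{\bf Proof of lemma \ref{lmax}.}
Set $G(s)=\|\Delta e^{s\Delta/2}\zeta\|_{L^2}$. Expanding in eigenfunctions, we find $\int_0^\infty G^2\,ds=\|d\zeta\|^2_{L^2}$. By \eqref{smooth},
\[
\|d\,e^{\sigma\Delta}\zeta\|_{L^\infty}\le\int_\sigma^\infty\|d\,e^{s\Delta}\Delta\zeta\|_{L^\infty}\,ds\le C\int_\sigma^\infty G(s)\,\frac{ds}s .
\]
Hardy's inequality concludes the proof.\hfill$\square$

\subsection{Lorentz spaces}
We use three facts, for which we refer to \cite[Chapter 3]{H2}. The function $1/d$ is bounded in $L^{2,\infty}(\Sigma)$, uniformly in the centre. We have $\int|fg|\le C\|f\|_{L^{2,1}}\|g\|_{L^{2,\infty}}$. Finally, if $\Delta b=*(df\wedge dg)$ on $\Sigma$, the improved Wente inequality of \cite{CLMS} gives
\begin{equation}\label{wente}
\|db\|_{L^{2,1}}\le C\|df\|_{L^2}\|dg\|_{L^2}.
\end{equation}

\subsection{Previous results: local energy and $\eps$-regularity}
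For every Lipschitz function $\varphi(y,t)$, equation \eqref{flow} gives
\begin{equation}\label{loc}
\frac d{dt}\int_\Sigma\varphi\,e+\int_\Sigma\varphi|\p_tu|^2=\int_\Sigma e\,\p_t\varphi-\int_\Sigma\langle\p_tu,du(\nabla\varphi)\rangle .
\end{equation}
Let $\chi$ be a cut-off function equal to $1$ on a ball of radius $r$ and supported in the double ball. Taking $\varphi=\chi^2$, we get for $t'<t$
\begin{equation}\label{drift}
\Big|\int_\Sigma\chi^2e(t)-\int_\Sigma\chi^2e(t')\Big|\le D(t',t)+C\,\frac{\sqrt{t-t'}}r\sqrt{D(t',t)} .
\end{equation}

\begin{thm}[$\eps$-regularity, \cite{St,St2}]\label{ereg}
There is $\eps_0>0$ with the following property. If $r\le\eps_0$, $r^2\le t<T$, and $E(u(t');B(y,r))\le\eps\le\eps_0$ for all $t'\in[t-r^2,t]$, then $r|du(y,t)|\le C\sqrt\eps$.
\end{thm}

The dependence on $\eps$ follows from the bound $r|du|\le C$ on a smaller cylinder, Bochner's formula and the mean value inequality.

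\section{$L^{2,\infty}$ estimate in the neck}

\begin{lemma}\label{lweak}
Under the assumption \eqref{neck} there are $\eps_k\to0$ such that
\[
|du(t_k)|\le\frac{\eps_k}{\dist(x_k,\cdot)}\quad\hbox{on }\Omega_k(2).
\]
In particular $\|du(t_k)\|_{L^{2,\infty}(\Omega_k(2))}\to0$.
\end{lemma}

\noindent{\bf Proof of lemma \ref{lweak}.}
Let $y\in\Omega_k(2)$ and $r=\dist(x_k,y)/4$. The ball $B(y,2r)$ is covered by two of the annuli in \eqref{neck}, so its energy at time $t_k$ tends to $0$ uniformly in $y$. Since $D(t_k-R_k^2,t_k)\to0$, inequality \eqref{drift} shows the same for the energy of $B(y,r)$ at all times in $[t_k-r^2,t_k]$. We apply theorem \ref{ereg}.\hfill$\square$

\section{Estimates on the Noether currents}

In this section $X$ is a fixed Killing field and $J=J_X$. We take $0\le t_0<t_1<T$ with $h=t_1-t_0\le1$, and we write $\sigma=t_1-t$.

\subsection{Equations satisfied by $J$}
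In the coordinates of $\R^m$ we have $J=\sum_lX^l(u)\,du^l$. Set $K=\langle\p_tu,X(u)\rangle$. Since $\nabla X$ is skew-symmetric, $\dv J=\langle\tau(u),X(u)\rangle$. Hence
\begin{equation}\label{system}
\dv J=K,\qquad dJ=\sum_ld(X^l(u))\wedge du^l,\qquad \p_tJ=dK+Q,
\end{equation}
where
\[
Q=\sum_l\Big(\p_t(X^l(u))\,du^l-\p_tu^l\,d(X^l(u))\Big),\qquad |Q|\le C|\p_tu||du| .
\]

\begin{lemma}\label{ldual}
For every smooth function $\zeta$ on $\Sigma$,
\begin{equation}\label{dual}
\int_\Sigma\langle J(t_1),d\zeta\rangle=\int_\Sigma\langle J(t_0),d\,e^{h\Delta}\zeta\rangle+\int_{t_0}^{t_1}\!\!\int_\Sigma\langle Q,d\,e^{\sigma\Delta}\zeta\rangle .
\end{equation}
\end{lemma}

\noindent{\bf Proof of lemma \ref{ldual}.}
The function $z=e^{\sigma\Delta}\zeta$ solves $\p_tz+\Delta z=0$. By \eqref{system},
\[
\frac d{dt}\int_\Sigma\langle J,dz\rangle=\int_\Sigma\langle Q,dz\rangle-\int_\Sigma K\,(\Delta z+\p_tz)=\int_\Sigma\langle Q,dz\rangle .
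\]
We integrate from $t_0$ to $t_1$.\hfill$\square$

\subsection{A weighted estimate on $du$}
Fix a centre $x\in\Sigma$ and set
\[
W=\frac d{d^2+\sigma}.
\]
The next lemma holds for every target.

\begin{lemma}\label{lweight}
We have $\displaystyle\int_{t_0}^{t_1}\!\!\int_\Sigma W^2|du|^2\le20E_0$.
\end{lemma}

\noindent{\bf Proof of lemma \ref{lweight}.}
The function $\psi=\sigma/(\sigma+d^2)$ satisfies
\begin{equation}\label{psi}
0\le\psi\le1,\qquad \p_t\psi=-W^2,\qquad |\nabla\psi|\le2W .
\end{equation}
Thus \eqref{loc} gives, for $t<t_1$,
\[
\frac d{dt}\int_\Sigma\psi\,e\le-\frac12\int_\Sigma W^2|du|^2+2\int_\Sigma W|du||\p_tu|
\le-\frac14\int_\Sigma W^2|du|^2+4\int_\Sigma|\p_tu|^2 .
\]
We integrate in time.\hfill$\square$

\subsection{Estimating the residue}
The following is the key estimate. It is uniform in the centre $x$ and in the time $t_1$.

\begin{prop}\label{pres}
For all $x\in\Sigma$ and $0<s_0\le1$,
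\[
\int_0^{s_0}|c_X(x,s,t_1)|\,ds\le C\Big(\frac{s_0}h+\sqrt{D(t_0,t_1)}\Big).
\]
\end{prop}

\noindent{\bf Proof of proposition \ref{pres}.}
We take $\zeta=p_s$ in \eqref{dual}, so that $e^{\sigma\Delta}\zeta=p_{s+\sigma}$. By \eqref{smooth},
\[
|c_X(x,s,t_1)|\le\frac Ch+C\int_{t_0}^{t_1}\!\!\int_\Sigma|\p_tu||du||dp_{s+\sigma}| .
\]
We now integrate in $s$. By \eqref{heat},
\[
\int_0^{s_0}|dp_{s+\sigma}|\,ds\le C\int_\sigma^\infty\frac d{s^2}\,e^{-d^2/Cs}\,ds+C\int_\sigma^2\frac{ds}s
\le C\,\frac{1-e^{-d^2/C\sigma}}d+C\log\frac2\sigma ,
\]
and the first term on the right is at most $CW$. The Cauchy--Schwarz inequality yields
\[
\int_0^{s_0}|c_X|\,ds\le C\,\frac{s_0}h+C\sqrt{D(t_0,t_1)}\left(\int_{t_0}^{t_1}\!\!\int_\Sigma\Big(W^2+\log^2\frac2\sigma\Big)|du|^2\right)^{1/2}.
\]
The last factor is bounded, by lemma \ref{lweight} and the bound on the energy.\hfill$\square$

\subsection{$L^{2,1}$-estimate on $J$ up to a small error}

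\begin{prop}\label{pdec}
We can write $J(t_1)=J'+J''$ with
\[
\|J'\|_{L^{2,1}(\Sigma)}\le\frac Ch,\qquad \|J''\|_{L^2(\Sigma)}\le C\sqrt{D(t_0,t_1)} .
\]
\end{prop}

\noindent{\bf Proof of proposition \ref{pdec}.}
Consider the Hodge decomposition $J=da+*db+\beta$, where $\beta$ is harmonic and $a$ has mean zero. By \eqref{system} and \eqref{wente}, $db$ is bounded in $L^{2,1}$. So is $\beta$, which lies in a finite dimensional space. By \eqref{smooth} and Poincar\'e's inequality, $\|d\,e^{h\Delta}a(t_0)\|_{L^\infty}\le C/h$.

It remains to estimate $J''=d\zeta$, where $\zeta=a(t_1)-e^{h\Delta}a(t_0)$. Identity \eqref{dual} for this $\zeta$ and lemma \ref{lmax} give
\[
\|d\zeta\|_{L^2}^2=\int_{t_0}^{t_1}\!\!\int_\Sigma\langle Q,d\,e^{\sigma\Delta}\zeta\rangle
\le C\int_{t_0}^{t_1}\|\p_tu\|_{L^2}\|d\,e^{\sigma\Delta}\zeta\|_{L^\infty}\,dt
\le C\sqrt{D(t_0,t_1)}\,\|d\zeta\|_{L^2}.
\]
This proves the proposition.\hfill$\square$

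\section{Proof of theorem \ref{th1}}

We begin with (ii). We write $u_k=u(t_k)$ and take $x_k$ as the centre. We apply the results of section 3 with $t_1=t_k$ and $t_0=t_k-h$, where $h>0$ is small and fixed. Whether $T$ is finite or not,
\begin{equation}\label{diss}
\lim_{h\to0}\limsup_{k\to\infty}D(t_k-h,t_k)=0 .
\end{equation}

\subsection{The energy of the neck}
For each current $J=J_{X_i}(t_k)$, proposition \ref{pdec} gives
\[
\int_{\Omega_k(2)}|J|^2\le\frac Ch\,\|du_k\|_{L^{2,\infty}(\Omega_k(2))}+C\sqrt{D(t_k-h,t_k)} .
\]
We let $k\to\infty$ and then $h\to0$. Lemma \ref{lweak}, \eqref{diss} and \eqref{frame} show that
\begin{equation}\label{noenergy}
\lim_{k\to\infty}E(u_k;\Omega_k(2))=0 .
\end{equation}

\subsection{The oscillation of the neck}
We follow the curve of averages
\[
\bar u_k(s)=\int_\Sigma u_k\,p_s\in\R^m .
\]
By \eqref{frame}, $\bar u_k'(s)=-\sum_i\int_\Sigma Y_i(u_k)\langle J_{X_i},dp_s\rangle$. We freeze $Y_i$ at an arbitrary point $\xi\in\R^m$, and obtain
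\begin{equation}\label{speed}
|\bar u_k'(s)|\le C\sum_i|c_{X_i}(x_k,s,t_k)|+C\int_\Sigma|u_k-\xi||du_k||dp_s| .
\end{equation}

We show that the last term is quadratic in the energy of the nearby annuli. Fix $j_0$ such that $2^{j_0+3}$ is less than the injectivity radius. For integers $j\le j_0+1$, let $U_j=\{2^j\le d<2^{j+1}\}$ and let $\xi_j$ be the mean of $u_k$ on $U_j$. For $j\le j_0$, set $e_j=\|du_k\|_{L^2(U_j\cup U_{j+1})}$. Poincar\'e's inequality gives
\[
\|u_k-\xi_j\|_{L^2(U_j)}\le C\,2^je_j,\qquad |\xi_{j+1}-\xi_j|\le Ce_j .
\]
Let $4^l\le s\le4^{l+1}$ with $l\le\min(j_0,-1)$, and choose $\xi=\xi_l$. Then
\[
\int_{U_j}|u_k-\xi_l||du_k|\le C\,2^je_j\sum_{i\in[j,l]}e_i ,
\]
where $[j,l]$ is the set of integers between $j$ and $l$, in either order.

We now use \eqref{heat}. The term $1/s$ in the bound on $|dp_s|$ contributes at most $Cs^{-1/2}$ to \eqref{speed}, by the Cauchy--Schwarz inequality. The region $d\ge2^{j_0+1}$ contributes at most $C$. The rest is bounded by
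\[
\frac C{4^l}\sum_{j\le j_0}4^{j-l}\exp\Big(-\frac{4^{j-l}}C\Big)\sum_{i\in[j,l]}(e_j^2+e_i^2)
\le\frac C{4^l}\sum_{i\le j_0}2^{-|i-l|}e_i^2 .
\]
Therefore
\begin{equation}\label{block}
\int_{4^l}^{4^{l+1}}|\bar u_k'|\,ds\le C\sum_i\int_{4^l}^{4^{l+1}}|c_{X_i}|\,ds+C\,2^l+C\sum_{i\le j_0}2^{-|i-l|}e_i^2 .
\end{equation}

Let $\Lambda\ge16$ and $I_k=[\Lambda^2r_k^2,R_k^2/\Lambda^2]$. We sum \eqref{block} over the $l$ with $\Lambda r_k/2\le2^l\le R_k/\Lambda$, whose intervals cover $I_k$. The indices $i$ with $2r_k\le2^i\le R_k/8$ contribute at most $CE(u_k;\Omega_k(2))$. For every other index, $\sum_l2^{-|i-l|}\le C/\Lambda$, while $\sum_ie_i^2\le4E_0$. With proposition \ref{pres} we get
\[
\int_{I_k}|\bar u_k'|\,ds\le C\Big(\frac{R_k^2}h+\sqrt{D(t_k-h,t_k)}+R_k+E(u_k;\Omega_k(2))+\frac1\Lambda\Big).
\]
By \eqref{diss} and \eqref{noenergy},
\begin{equation}\label{length}
\limsup_{k\to\infty}\int_{I_k}|\bar u_k'|\,ds\le\frac C\Lambda .
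\end{equation}

Finally, let $y\in\Omega_k(\Lambda)$ and $s=d(y)^2\in I_k$. The annulus $\{2\sqrt s/\Lambda\le d<\Lambda\sqrt s/2\}$ contains $y$ and lies in $\Omega_k(2)$. By lemma \ref{lweak}, the oscillation of $u_k$ on it is at most $C\eps_k\log\Lambda$. By \eqref{heat}, the integral of $p_s$ over its complement is at most $C\Lambda^{-2}$. Hence
\[
|u_k(y)-\bar u_k(s)|\le C\eps_k\log\Lambda+C\Lambda^{-2}.
\]
Together with \eqref{length}, this gives $\limsup_k\osc_{\Omega_k(\Lambda)}u_k\le C/\Lambda$, and (ii) is proved.

\subsection{Continuity of the body map}
Suppose that $u(T)$ has no limit at a singular point $x_0$, which we take as the centre. Then there are $c>0$ and $0<a_k<b_k\to0$ such that the oscillation of $u(T)$ on $\{a_k\le d\le b_k\}$ is at least $c$.

Set $r_k=a_k^2$ and $R_k=\sqrt{b_k}$. Choose $t_k\in(T-\frac1k,T)$ such that $u(t_k)$ is $\frac1k$-close to $u(T)$ in $C^1(\{r_k\le d\le2R_k\})$. Since $u(T)$ has finite energy, \eqref{neck} holds with $x_k=x_0$. For each $\Lambda$, the neck $\Omega_k(\Lambda)$ contains $\{a_k\le d\le b_k\}$ when $k$ is large. This contradicts (ii), and theorem \ref{th1} is proved.\hfill$\blacksquare$

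\section{Proof of theorem \ref{th2}}

We first reduce to the case $N=SU(n)$, by the Cartan immersion. Let $s_p$ be the geodesic symmetry of $N$ at $p$. Fix $o\in N$, and embed the identity component of the isometry group of $N$ in some $SU(n)$. The map $\iota(p)=s_ps_o$ sends each nonconstant geodesic to a translate of a nonconstant one-parameter group of transvections. So $\iota$ is an immersion with $\nabla d\iota=0$. Hence $\iota\circ u$ solves the flow into $SU(n)$, and $|d(\iota\circ u)|$ is comparable to $|du|$. From now on $N=SU(n)$, with the metric $|Z|^2=\tr Z^*Z$.

We work in isothermal coordinates centred at $x_0$, on a disc which contains no other singular point and where the metric is $\varrho|dx|^2$ with $\frac12\le\varrho\le2$. The balls $B_r$, the gradients and the integrals are now Euclidean. Identity \eqref{loc} keeps its form, with $\varrho|\p_tu|^2$ in place of $|\p_tu|^2$. We set
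\[
\sigma=T-t,\qquad W=\frac{|x|}{|x|^2+\sigma},\qquad P_r=B_r\times(T-r^2,T),
\]
\[
\omega(r)=\iint_{P_r}\big(|\p_tu|^2+W^2|\nabla u|^2\big),\qquad \eta(r)=\omega(4r)-\omega(r).
\]
Letting $t_1\to T$ in lemma \ref{lweight}, we see that $\omega$ is finite. Thus $\omega(r)\to0$ as $r\to0$. By \eqref{loc}, the measures $e(t)\,dx$ have a limit as $t\to T$. It equals $e(T)\,dx+\Theta\delta_0$ for some $\Theta\ge0$. In Claims 2 and 3 the constants depend only on $n$ and $E_0$.

\medskip
\noindent{\bf Claim 1: for every $\delta>0$, $\liminf_{t\to T}E(u(t);B_{\delta\sqrt\sigma})\ge\Theta$.}
\medskip

Apply \eqref{drift} with $r=\delta\sqrt\sigma/2$, between $t$ and a later time which tends to $T$. We get $E(u(t);B_{\delta\sqrt\sigma})\ge\Theta-D(t,T)-C\delta^{-1}\sqrt{D(t,T)}$, and $D(t,T)\to0$.\hfill$\square$

\medskip
On $B_{4r}\times(T-2r^2,T-r^2)\subset P_{4r}\setminus P_r$ we have $W\ge|x|/(18r^2)$. So there is a time $t_r\in(T-2r^2,T-r^2)$ at which
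\begin{equation}\label{good}
\int_{B_{4r}}\Big(r^2|\p_tu|^2+\frac{|x|^2}{r^2}|\nabla u|^2\Big)(t_r)\,dx\le C\eta(r).
\end{equation}

\noindent{\bf Claim 2: for small $r$, $E(u(t_r);B_{2r})\le\Theta+C\eta(r)$.}
\medskip

We apply proposition \ref{pvalli} of the appendix to $v(x)=u(rx,t_r)$, whose tension is $r^2\varrho\,\p_tu$. By \eqref{good},
\[
\dist\big(E(u(t_r);B_r),8\pi\Z\big)\le C\eta(r).
\]
As $r\to0$, $E(u(t_r);B_r)$ tends to $\Theta$. Indeed, the lower bound is Claim 1, and the upper bound follows from the convergence of the energy measures. Hence $\Theta\in8\pi\Z$, and for small $r$ it is the point of $8\pi\Z$ nearest to $E(u(t_r);B_r)$. The energy of $B_{2r}\setminus B_r$ is at most $C\eta(r)$ by \eqref{good}.\hfill$\square$

\medskip
\noindent{\bf Claim 3: for small $r$, $\omega(r)\le C\eta(r)$.}
\medskip

Let $\chi$ be a cut-off function equal to $1$ on $B_r$ and supported in $B_{2r}$. Let $\psi=\sigma/(\sigma+|x|^2)$ and $\varphi=\chi^2(1+\psi/16)$. We use \eqref{loc}, \eqref{psi} and the inequality $2W|\nabla u||\p_tu|\le\frac14W^2|\nabla u|^2+4|\p_tu|^2$. This gives
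\[
\frac d{dt}\int\varphi\,e+\int\chi^2\Big(\frac14|\p_tu|^2+\frac1{64}W^2|\nabla u|^2\Big)\le\frac Cr\int_{B_{2r}\setminus B_r}|\p_tu||\nabla u| .
\]
We integrate from $t_r$ to $T$. On $(B_{2r}\setminus B_r)\times(t_r,T)$ we have $1/r\le6W$, so the right hand side contributes at most $C\eta(r)$. By Claim 2,
\[
\int\varphi\,e\,(t_r)\le\tfrac{17}{16}\Theta+C\eta(r).
\]
Since $\psi\ge(1+\delta^2)^{-1}$ on $B_{\delta\sqrt\sigma}$, Claim 1 gives $\liminf_{t\to T}\int\varphi\,e\ge\frac{17}{16}\Theta$. The terms in $\Theta$ cancel, and the claim follows.\hfill$\square$

\medskip
We now use Widman's hole-filling argument. Claim 3 reads $\omega(r)\le\frac C{C+1}\,\omega(4r)$. By iteration, $\omega(r)\le Cr^{2\alpha}$ for small $r$, with $\alpha\in(0,1)$ depending only on $n$ and $E_0$. From here on, $C$ may depend on $u$.

\medskip
\noindent{\bf Claim 4: for small $r$ and $T-r^2\le t<T$, $\displaystyle\int_{B_r}|x|^2|\nabla u(t)|^2\le Cr^{2+2\alpha}$.}
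\medskip

Take $\varphi=|x|^2\chi^2$ in \eqref{loc} and integrate from $t_r$ to $t$. On $P_{2r}$ we have $|\nabla\varphi|\le C|x|\le Cr^2W$. With \eqref{good} we obtain
\[
\int\varphi\,e\,(t)\le Cr^2\eta(r)+Cr^2\iint_{P_{2r}}|\p_tu|\,W|\nabla u|\le Cr^2\omega(4r).
\]
This proves the claim.\hfill$\square$

\medskip
To conclude, let $|y|$ and $\sigma>0$ be small, and apply Claim 4 with $r=2(|y|+\sqrt\sigma)$. At all times in $[t-|y|^2,t]$, the energy of the ball $B(y,|y|/2)$ is at most
\[
C\,\frac{r^{2+2\alpha}}{|y|^2}\le C\Big(|y|^{2\alpha}+\frac{\sigma^{1+\alpha}}{|y|^2}\Big).
\]
This is less than $\eps_0$ when $|y|$ is small and exceeds a large multiple of $\sigma^{(1+\alpha)/2}$. Theorem \ref{ereg} then gives \eqref{rate} for $t<T$, and the case $t=T$ follows in the limit. In particular $|du(T)|\le Cd^{\alpha-1}$ near each singular point, so $u(T)\in C^{0,\alpha}$.\hfill$\blacksquare$

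\appendix
\section{Quantization of the energy of almost harmonic maps into $SU(n)$}

\begin{prop}\label{pvalli}
For $n\ge2$ and $M>0$ there is $C$ such that every smooth map $v:B_4\subset\R^2\to SU(n)$ with $E(v;B_4)\le M$ satisfies
\[
\dist\big(E(v;B_1),8\pi\Z\big)\le C\int_{B_4}\big(|\tau(v)|^2+|x|^2|\nabla v|^2\big)\,dx .
\]
\end{prop}

\noindent{\bf Proof of proposition \ref{pvalli}.}
Let $\delta^2$ be the integral on the right. The left hand side is at most $4\pi$, so we may assume that $\delta$ is small.

\medskip
\noindent\emph{Step 1: cutting off.}
On a disc where the energy is small, the $W^{2,2}$ norm of $v$ minus its mean on the half disc is at most $C(\|\nabla v\|_{L^2}+\|\tau(v)\|_{L^2})$, see \cite[Lemma 2.1]{DT}. Since $E(v;B_4\setminus B_1)\le\delta^2$, we can write $v=v_0\exp w$ on $B_3\setminus B_2$, with $v_0$ constant and $\|w\|_{W^{2,2}}\le C\delta$. Multiplying $w$ by a cut-off function, we get a smooth map $\tilde v:\R^2\to SU(n)$, equal to $v$ on $B_2$ and constant outside $B_{5/2}$. The form $\mu=\tilde v^{-1}d\tilde v$ satisfies $\dv\mu=\tilde v^{-1}\tau(\tilde v)$, and
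\begin{equation}\label{cut}
\|\dv\mu\|_{L^2}+\||x|\mu\|_{L^2}\le C\delta,\qquad |E(\tilde v)-E(v;B_1)|\le C\delta^2 .
\end{equation}

\noindent\emph{Step 2: the energy as a Chern--Simons invariant.}
For $\theta\in S^1=\R/2\pi\Z$ consider the connection
\[
A=\tfrac12(1-\cos\theta)\,\mu+\tfrac12\sin\theta\,*\mu .
\]
We have $d\mu+\mu\wedge\mu=0$, $*\mu\wedge*\mu=\mu\wedge\mu$ and $\mu\wedge*\mu+*\mu\wedge\mu=0$. So the curvature of $A$ is $F\,dx_1\wedge dx_2$ with $F=\frac12\sin\theta\,\dv\mu$.

Let $\mathbb B=B+\xi\,d\theta$ be a compactly supported $\mathfrak{su}(n)$ connection on $\R^2\times S^1$, and let $F_B=dB+B\wedge B$ be the curvature of $B$ on $\R^2$. Its Chern--Simons integral is
\begin{equation}\label{cs}
CS(\mathbb B)=\int\tr\big(\mathbb B\wedge d\mathbb B+\tfrac23\mathbb B\wedge\mathbb B\wedge\mathbb B\big)
=\int_0^{2\pi}\!\!\int_{\R^2}\tr\big(2\xi F_B-B\wedge\p_\theta B\big)\,d\theta .
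\end{equation}
Under a gauge transformation $\gamma:\R^2\times S^1\to SU(n)$ equal to the identity outside a compact set, it changes by an element of $8\pi^2\Z$, see \cite{F}. For $\mathbb B=A$ we have
\[
\tr(A\wedge\p_\theta A)=\tfrac14(\cos\theta-1)\tr(\mu\wedge*\mu)=\tfrac14(1-\cos\theta)|\mu|^2dx_1\wedge dx_2 ,
\]
so $CS(A)=-\pi E(\tilde v)$. It therefore suffices to find $\gamma$ such that the transformed connection
\[
B=\gamma^{-1}d\gamma+\gamma^{-1}A\gamma,\qquad \xi=\gamma^{-1}\p_\theta\gamma
\]
satisfies $|CS(\mathbb B)|\le C\delta^2$. We shall use the identity
\begin{equation}\label{var}
\p_\theta B=d\xi+[B,\xi]+\gamma^{-1}(\p_\theta A)\gamma .
\end{equation}

\noindent\emph{Step 3: the axial gauge.}
On $\{x_1\le3\}$ define $\gamma$ by $\p_1\gamma+A_1\gamma=0$, with $\gamma=\mathrm{Id}$ for $x_1\le-3$. Then $\gamma=\mathrm{Id}$ for $|x_2|\ge5/2$, and
\[
B_1=0,\qquad \p_1B_2=\gamma^{-1}F\gamma .
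\]
Introduce the functions of $x_2$
\[
f=\int_\R|\dv\mu|\,dx_1,\qquad a=\int_\R|\mu|\,dx_1,\qquad b=f(1+a).
\]
By \eqref{cut} and the bound on the energy, $\int b\,dx_2\le C\delta$.

We have $|B_2|\le Cf$. The first component of \eqref{var} gives $|\p_1\xi|\le C|\mu|$, hence $|\xi|\le Ca$. From
\[
\p_1\p_\theta B_2=\gamma^{-1}(\p_\theta F)\gamma+[\gamma^{-1}F\gamma,\xi]
\]
we get $|\p_\theta B_2|\le Cb$. The second component of \eqref{var} then gives $|\p_2\xi|\le C|\mu|+Cb$.

It follows that $|\xi|\le C\int b\le C\delta$ on the right side of the square $[-3,3]^2$, while $\xi=0$ on the other three sides. Integrating along the ray from a point $x$ of the square to its boundary, we obtain
\[
|\xi(x)|\le C\int_1^\infty|x||\mu(\lambda x)|\,d\lambda+C\delta .
\]
The $L^2$ norm of $x\mapsto|x||\mu(\lambda x)|$ is $\lambda^{-2}\||x|\mu\|_{L^2}$. So $\|\xi\|_{L^2([-3,3]^2)}\le C\delta$. Since $B_1=0$, the term $B\wedge\p_\theta B$ vanishes. Hence the region $\{x_1\le3\}$ contributes at most $C\|\xi\|_{L^2}\|\dv\mu\|_{L^2}\le C\delta^2$ to \eqref{cs}.

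\medskip
\noindent\emph{Step 4: closing the gauge.}
For $5/2\le x_1\le3$, the map $\gamma$ depends only on $(x_2,\theta)$, and $\gamma^{-1}\p_2\gamma=B_2$. So $|\gamma-\mathrm{Id}|\le C\delta$ there, and $\gamma=\exp\kappa$ with $\kappa=0$ for $|x_2|\ge5/2$. The bounds of Step 3 give
\[
|\kappa|+|\p_\theta\kappa|\le C\delta,\qquad |\p_2\kappa|+|\p_\theta\p_2\kappa|\le Cb .
\]
For $x_1\ge3$ we set $\gamma=\exp(\chi(x_1)\kappa)$, where $\chi=1$ near $3$ and $\chi=0$ on $[4,\infty)$. In this region $F_B=0$, and
\[
|B_1|+|\p_\theta B_1|\le C\delta,\qquad |B_2|+|\p_\theta B_2|\le Cb .
\]
Its contribution to \eqref{cs} is thus at most $C\delta\int b\le C\delta^2$.

Altogether $\dist(\pi E(\tilde v),8\pi^2\Z)\le C\delta^2$, and \eqref{cut} concludes the proof.\hfill$\square$

\end{document}
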